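\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\renewcommand{\thesubsection}{\thesection.\alph{subsection}}
\newcommand{\Proof}{\noindent{\sc Proof.\ }}
\newcommand{\Remark}{\medskip\noindent{\bf Remark.} }
\newcommand{\Example}{\medskip\noindent{\bf Example.} }
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cor}{Cor}

\begin{document}
\title{Division algebras of degree five are cyclic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents
\newpage

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

\noindent {\it Cyclicity in prime degree.} A division algebra of degree $n$
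over a field $K$ is a division ring $A$ with centre $K$ and of dimension
$n^2$ over $K$. It is called {\it cyclic} if it contains a cyclic extension of
$K$ of degree $n$. Algebras of degree $2$ are cyclic, and Wedderburn \cite{W}
proved in 1921 that so are those of degree $3$. Albert found non-cyclic
algebras of degree $4$, and Amitsur \cite{Am} found algebras of composite
degree with no Galois maximal subfield at all. Whether every division algebra
of {\it prime} degree is cyclic is a question going back to Albert. It is the
first problem in the survey \cite{ABGV}, where it is recorded as open for
every prime $p\geq 5$.

For $p=5$, Brauer \cite{Br} showed that $A$ becomes cyclic after two quadratic
extensions and a cubic extension of the centre. Cyclicity over $K$ itself is
known for special centres, such as global fields or function fields of
$q$-adic curves with $q\neq 5$ \cite{Sa}. It is also known for special
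algebras, such as those with a dihedral splitting field (Rowen--Saltman
\cite{RS}, Matzri \cite{Ma}). We settle the question in degree five.

\begin{thm}\label{five}
Let $A$ be a division algebra of degree $5$ over an arbitrary field $K$. Then
\begin{itemize}
\item[i)] there is an element $x$ of $A$, not in $K$, such that $x^5\in K$;
\item[ii)] $A$ is cyclic.
\end{itemize}
\end{thm}

\noindent Nothing is assumed about the characteristic of $K$ or about the roots
of unity it contains. The passage from (i) to (ii) is a classical criterion of
Albert, which we recall in the Appendix.

\begin{cor}\label{thirty}
\begin{itemize}
\item[i)] A division algebra whose degree divides $30$ is cyclic. A division
algebra whose degree divides $60$ has a maximal subfield which is an abelian
extension of its centre.
\item[ii)] Let $n$ be one of $5,10,15,30$ and let $k$ be a field containing a
primitive $n$-th root of unity. Then the essential dimension of
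${\bf PGL}_n$ over $k$ is $2$.
\end{itemize}
\end{cor}

\noindent For comparison, the upper bound for ${\bf PGL}_5$ obtained in
\cite{LRRS} is $6$.
\medskip

\noindent {\it Involutions of the second kind.} Theorem~\ref{five} concerns
the inner forms of ${\bf PGL}_5$, and our method also reaches the outer ones.
Let $L/K$ be a separable quadratic extension and let $B$ be a division algebra
with centre $L$. A {\it unitary involution} of $B$ is an anti-automorphism of
order two which induces the non-trivial automorphism of $L/K$. Algebras of
degree $3$ with such an involution were described by Haile, Knus, Rost and
Tignol (\cite{HK}, \cite{HKRT}; see also \cite{KMRT}, \S 19). We obtain the
following description in degree $5$.

\begin{thm}\label{unitary}
Let $B$ be a division algebra of degree $5$ over $L$ which admits a unitary
involution. Then
\begin{itemize}
\item[i)] there are a unitary involution $\tau'$ of $B$ and an element $x$ of
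$B$, not in $L$, such that $\tau'(x)=x$ and $x^5\in K$;
\item[ii)] $B$ has a maximal subfield which is Galois over $K$, with group the
dihedral group of order $10$.
\end{itemize}
\end{thm}
\medskip

\noindent {\it Vanishing coefficients in higher degree.} We write the reduced
characteristic polynomial of an element $x$ of $A$ as
$$
T^n-s_1(x)T^{n-1}+s_2(x)T^{n-2}-\cdots+(-1)^ns_n(x)\ ,
$$
so that $s_1=\Trd$ and $s_n=\Nrd$. In prime degree, cyclicity amounts to
solving $s_1=\cdots=s_{n-1}=0$ by a non-central element. One may therefore ask
how many of these equations can be solved in general. Rowen \cite{R} solved
$\Trd(x)=\Trd(x^2)=0$ in every odd degree. Haile \cite{H} solved
$s_1=s_{n-1}=0$, which is also the first step in Brauer's treatment of degree
$5$. The next theorem combines the two results.

\begin{thm}\label{odd}
Let $A$ be a division algebra of odd degree $n\geq 3$ over a field $K$. Each of
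the following systems has a non-central solution in $A$:
\begin{itemize}
\item[i)] $s_1(x)=s_2(x)=s_{n-1}(x)=0$;
\item[ii)] $s_1(x)=s_2(x)=s_{n-2}(x)=0$.
\end{itemize}
\end{thm}

\noindent A fourth equation can be added after a small extension of the centre.

\begin{thm}\label{prime}
Let $A$ be a division algebra of prime degree $p\geq 5$ over a field $K$. There
are an extension $K'/K$ of degree at most $(p-3)/2$ and a non-central element
$x$ of $A\otimes_KK'$ such that
$$
s_1(x)=s_2(x)=s_3(x)=s_{p-1}(x)=0\ .
$$
\end{thm}

\noindent For $p=5$ the extension is trivial and this is Thm.~\ref{five}~(i).
For $p\geq 7$ there remain $p-5$ equations, and we do not decide cyclicity in
those degrees.
\medskip

\noindent {\it The alternating form.} We now describe the computation on which
these results rest. Let $E$ be a separable maximal subfield of $A$. Over a
separable closure of $K$ we may view $A$ as an algebra of matrices in which $E$
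consists of diagonal matrices.

\begin{defn}\label{normalised}
{\rm An element $z=(z_{ij})$ of $A$ is {\it normalised} with respect to $E$ if
its entries are all non-zero and $z_{ij}z_{ji}=z_{ii}z_{jj}$ for all $i$ and
$j$.}
\end{defn}

\noindent Such elements exist when $n$ is odd. This is in substance Rowen's
theorem on normalised Brauer factor sets \cite{R}, and we shall prove it in a
form adapted to involutions. To $z$ we attach a linear form $\ell$ and a
trilinear form $b$ on the $K$-vector space $E$:
$$
\ell(u)=\Trd(uz)\ ,\qquad
b(u,v,v')=\Trd(uzvzv'z)-\Trd(uzv'zvz)\ .
$$

\begin{prop}\label{key}
Let $z$ be normalised. The form $b$ is alternating. Let $c$ and $c'$ be
linearly independent elements of $E$ and put
$$
w=c'zc-czc'\ ,\qquad x=c^{-1}w\ .
$$
Then $x$ is non-central and
\begin{itemize}
\item[i)] $s_1(x)=0$;
\item[ii)] $s_2(x)=\ell(c)\,\ell(c'^2/c)-\ell(c')^2$;
\item[iii)] $s_3(x)=b(c,c',c'^2/c)$;
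\item[iv)] $s_{n-1}(x)=\Nrd(x)\Trd(w^{-1}c)$.
\end{itemize}
\end{prop}

\noindent Up to a scalar, $w$ depends only on the plane $\Pi$ spanned by $c$
and $c'$. Call $\Pi$ {\it singular} for $b$ if $b(\Pi,\Pi,E)=0$. If $\Pi$ is
singular and lies in the kernel of $\ell$, then $s_1$, $s_2$ and $s_3$ vanish
on $c^{-1}w$ for {\it every} non-zero $c$ in $\Pi$. We remain free to move $c$
in $\Pi$, and by (iv) the equation $s_{n-1}=0$ is linear in $c$. Finally, in
dimension five such a plane always exists over the ground field.
\medskip

\noindent Let us make precise what is borrowed. Besides Rowen's normalisation,
we use the observation of Brauer and Haile that $\Trd(x^{-1})=0$ becomes a
linear condition when $x$ is rescaled by elements of $E$. The proof of
Thm.~\ref{odd}~(ii) adapts a device of Mestre \cite{Me}, who constructed
coverings of the line with odd ramification from the kernel of an alternating
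matrix of odd size. Alternating matrices are also central to the recent work
\cite{AS} on cubic surfaces and \cite{STZ} on Noether's problem, although no
result of these two papers is needed here. The new ingredients are the element
$w$ and formula (iii), which replaces a cubic equation on $A$ by a question
about an alternating form on $E$.

\section{Normalised elements}

\subsection{Coordinates attached to a maximal subfield}\label{coord}

\noindent We refer to \cite{GS} for the standard facts on central simple
algebras. In Sections 1 to 3, $A$ is a division algebra of odd degree
$n\geq 3$ over $K$. The field $K$ is then infinite, since finite division rings
are commutative. We fix a separable maximal subfield $E$ of $A$, a separable
closure $K_s$ of $K$, and an isomorphism
$$
A\otimes_KK_s\cong M_n(K_s)
$$
which carries $E\otimes_KK_s$ onto the algebra $D$ of diagonal matrices. We
write $x_{ij}$ for the entries of $x\in A$ and $u_i$ for the diagonal entries
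of $u\in E$. If $u\neq 0$, then $u$ is invertible and so no $u_i$ is zero. The
primitive idempotents of $D$ are denoted by $e_1,\dots,e_n$.

In these coordinates $s_k(x)$ is the sum of the principal $k\times k$ minors of
$x$. Every non-zero $x$ in $A$ is invertible, and comparing the characteristic
polynomials of $x$ and $x^{-1}$ gives
\begin{equation}\label{inverse}
s_{n-k}(x)=\Nrd(x)\,s_k(x^{-1})\ .
\end{equation}

\subsection{Construction of normalised elements}

\noindent Let $U$ be the set of matrices in $M_n(K_s)$ with no zero entry. We
define a map $\Phi:U\rightarrow U$ by
$$
\Phi(g)_{ij}=\left(\frac{g_{ij}}{g_{ji}}\right)^{(n+1)/2}\
\prod_{k=1}^n g_{ki}\,g_{jk}\ .
$$
The exponent is an integer because $n$ is odd.

\begin{lemma}\label{Phi}
Let $g\in U$.
\begin{itemize}
\item[i)] For all $i$ and $j$ we have
$\Phi(g)_{ij}\Phi(g)_{ji}=\Phi(g)_{ii}\Phi(g)_{jj}$.
\item[ii)] Let $\gamma$ be a ring automorphism or anti-automorphism of
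$M_n(K_s)$ such that $\gamma(D)=D$. Then $\gamma(g)\in U$ and
$\Phi(\gamma(g))=\gamma(\Phi(g))$.
\end{itemize}
\end{lemma}

\Proof Both sides of (i) are equal to $\prod_k g_{ki}g_{ik}g_{kj}g_{jk}$.

For (ii), note that $\gamma$ induces an automorphism of the centre $K_s$. By
the Skolem--Noether theorem, $\gamma$ is obtained by applying this automorphism
to the entries, then possibly transposing, and then conjugating by an
invertible matrix. That matrix normalises $D$, so it is the product of a
permutation matrix and a diagonal matrix. It is therefore enough to treat each
of these four operations.

The formula for $\Phi$ is visibly compatible with automorphisms of $K_s$ and
with permutations of the indices. For the transpose we have
$$
\Phi(g^t)_{ij}=\left(\frac{g_{ji}}{g_{ij}}\right)^{(n+1)/2}\
\prod_k g_{ik}\,g_{kj}=\Phi(g)_{ji}\ .
$$
Finally, replace each $g_{ij}$ by $t_ig_{ij}t_j^{-1}$. The first factor of
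$\Phi(g)_{ij}$ is multiplied by $(t_i/t_j)^{n+1}$ and the product is multiplied
by $(t_j/t_i)^n$. Hence $\Phi(g)_{ij}$ is multiplied by $t_i/t_j$, as required.

\begin{prop}\label{exist}
The algebra $A$ contains an element which is normalised with respect to $E$.
More precisely, $A\cap U$ is non-empty, and for $g$ in $A\cap U$ the matrix
$\Phi(g)$ is such an element.
\end{prop}

\Proof Since $K$ is infinite, $A$ is Zariski dense in $M_n(K_s)$ and so meets
$U$. Let $g\in A\cap U$. For $\sigma\in\Gal(K_s/K)$, the automorphism
$1\otimes\sigma$ of $A\otimes_KK_s$ preserves $D$ and fixes $g$. By
Lemma~\ref{Phi}~(ii) it fixes $\Phi(g)$. Hence $\Phi(g)$ lies in $A$, and it is
normalised by Lemma~\ref{Phi}~(i).

\section{The element attached to a plane}

\noindent In this section we fix a normalised element $z$ of $A$, with its
forms $\ell$ and $b$. We prove Prop.~\ref{key} and then look for the planes to
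which it will be applied.

\subsection{Proof of Proposition~\ref{key}}

\noindent Put
$$
h_i=z_{ii}\ ,\qquad
\beta_{ijk}=z_{ij}z_{jk}z_{ki}-z_{ik}z_{kj}z_{ji}\ .
$$
Expanding the traces which define $\ell$ and $b$, we find
$$
\ell(u)=\sum_ih_iu_i\ ,\qquad
b(u,v,v')=\sum_{i,j,k}\beta_{ijk}\,u_iv_jv'_k\ .
$$
The quantity $\beta_{ijk}$ is invariant under cyclic permutations of its
indices, changes sign under a transposition, and vanishes when two indices
coincide. Therefore
\begin{equation}\label{bdet}
b(u,v,v')=\sum_{i<j<k}\beta_{ijk}\,
\det\begin{pmatrix}u_i&u_j&u_k\\ v_i&v_j&v_k\\ v'_i&v'_j&v'_k\end{pmatrix}\ ,
\end{equation}
and $b$ is alternating, whatever the characteristic.

Now let $y=c'/c$. We have $w_{ij}=(c'_ic_j-c_ic'_j)z_{ij}$, and so
\begin{equation}\label{entries}
x_{ij}=(y_i-y_j)\,c_j\,z_{ij}\ .
\end{equation}
As $y$ is not in $K$, the $y_i$ are not all equal. Thus $x$ has a non-zero
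entry off the diagonal and is non-central. In particular $w$ and $x$ are
invertible. The diagonal of $x$ is zero, which gives (i).

Since the diagonal is zero, the principal minor of $x$ on $\{i,j\}$ is
$-x_{ij}x_{ji}$. Using (\ref{entries}) and the relation $z_{ij}z_{ji}=h_ih_j$
we obtain
\begin{align*}
s_2(x)&=\sum_{i<j}(y_i-y_j)^2\,h_ic_i\,h_jc_j\\
&=\Big(\sum_ih_ic_i\Big)\Big(\sum_ih_ic_iy_i^2\Big)
-\Big(\sum_ih_ic_iy_i\Big)^2\ .
\end{align*}
This is $\ell(c)\ell(cy^2)-\ell(cy)^2$, which proves (ii).

In the same way, the principal minor of $x$ on $\{i,j,k\}$ is
$$
x_{ij}x_{jk}x_{ki}+x_{ik}x_{kj}x_{ji}
=(y_i-y_j)(y_j-y_k)(y_k-y_i)\,c_ic_jc_k\,\beta_{ijk}\ .
$$
By Vandermonde's formula,
$$
(y_i-y_j)(y_j-y_k)(y_k-y_i)\,c_ic_jc_k=
\det\begin{pmatrix}c_i&c_j&c_k\\ c_iy_i&c_jy_j&c_ky_k\\
c_iy_i^2&c_jy_j^2&c_ky_k^2\end{pmatrix}\ .
$$
Summing over $i<j<k$ and comparing with (\ref{bdet}) gives
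$s_3(x)=b(c,cy,cy^2)$, which is (iii).

Finally $x^{-1}=w^{-1}c$, so (iv) is the case $k=1$ of (\ref{inverse}).

\subsection{The main lemma}

\begin{lemma}\label{main}
Let $\Pi$ be a two-dimensional subspace of $E$ on which $\ell$ vanishes. Then
$A$ contains a non-central element $x$ with
$$
s_1(x)=s_2(x)=s_{n-1}(x)=0\ .
$$
If $\Pi$ is singular for $b$, then $x$ can be chosen so that also $s_3(x)=0$.
\end{lemma}

\Proof Choose a basis $a,a'$ of $\Pi$ and put $w=a'za-aza'$. By
Prop.~\ref{key}, $w$ is invertible. The $K$-linear form
$u\mapsto\Trd(w^{-1}u)$ on $\Pi$ vanishes at some non-zero vector $c$. Choose
$c'$ in $\Pi$ with $c\wedge c'=a\wedge a'$. The map $(u,v)\mapsto vzu-uzv$ is
$K$-bilinear and alternating, so
$$
c'zc-czc'=w\ .
$$
We may therefore apply Prop.~\ref{key} to $x=c^{-1}w$. Part (i) gives
$s_1(x)=0$. Part (ii) gives $s_2(x)=0$, because $\ell(c)=\ell(c')=0$. Part (iv)
gives $s_{n-1}(x)=0$, by the choice of $c$. If $\Pi$ is singular, part (iii)
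gives $s_3(x)=0$.

\subsection{Singular planes of alternating forms}

\noindent In this subsection $V$ is any finite-dimensional vector space over a
field $K$, $\ell$ is a linear form on $V$, and $b$ is an alternating trilinear
form on $V$. A plane with basis $a,a'$ is singular for $b$ exactly when
$b(a,a',V)=0$.

\begin{lemma}\label{planefive}
If $\dim V=5$, then $\ker\ell$ contains a plane which is singular for $b$.
\end{lemma}

\Proof Let $H$ be a subspace of dimension $4$ contained in $\ker\ell$, and let
$v$ be a vector outside $H$. Fix a non-zero alternating $4$-form $\Omega$ on
$H$. Every alternating trilinear form on $H$ can be written
$\Omega(a_0,\cdot,\cdot,\cdot)$ with $a_0\in H$. Apply this to the restriction
of $b$. Put $a=a_0$ if $a_0\neq0$, and otherwise let $a$ be any non-zero vector
of $H$. In both cases
$$
b(a,H,H)=0\ .
$$
The linear form $u\mapsto b(a,u,v)$ on $H$ has a kernel of dimension at least
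$3$. Choose $a'$ in this kernel, not proportional to $a$. Then $b(a,a',\cdot)$
vanishes on $H$ and at $v$, hence on $V$.
\medskip

\noindent The following generalisation is only needed for Thm.~\ref{prime}.

\begin{lemma}\label{planeodd}
Suppose that $\dim V=2m+1$ with $m\geq2$. There is an extension $K'/K$ of
degree at most $m-1$ such that $(\ker\ell)\otimes_KK'$ contains a plane which
is singular for $b$.
\end{lemma}

\Proof Choose a basis of $V$ and let $X=(X_1,\dots,X_{2m+1})$ be a vector of
indeterminates. Let $M(X)$ be the matrix of the alternating bilinear form
$b(X,\cdot,\cdot)$. Its entries are linear in $X$, and $M(X)X=0$. Let $P(X)$ be
the vector of signed Pfaffians of the principal submatrices of $M(X)$ of size
$2m$. Its entries are forms of degree $m$. Recall that $M(X)P(X)=0$, and that
an alternating matrix of size $2m+1$ has rank $2m$ if and only if one of these
Pfaffians is non-zero.

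We claim that $P(X)=Q(X)X$ for a form $Q$ of degree $m-1$, possibly zero. This
is clear if $P(X)=0$. Otherwise the kernel of $M(X)$ over $K(X)$ is a line
containing both $X$ and $P(X)$. Then $P_iX_j=P_jX_i$ for all $i,j$, so $X_i$
divides $P_i$ and the quotient does not depend on $i$. This proves the claim.

Restricting $Q$ to a plane in $\ker\ell$, we find an extension $K'$ of degree
at most $m-1$ and a non-zero vector $a$ in $(\ker\ell)\otimes_KK'$ with
$Q(a)=0$. The rank of $M(a)$ is then at most $2m-2$, so its kernel has
dimension at least $3$. This kernel meets $(\ker\ell)\otimes_KK'$ in a space of
dimension at least $2$. Choose $a'$ in this space, not proportional to $a$.
Then $a$ and $a'$ span the required plane.

\section{Algebras without involution}

\subsection{Proof of Theorem~\ref{five} and Corollary~\ref{thirty}}

\noindent Let $A$ have degree $5$. Choose a separable maximal subfield $E$ and,
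by Prop.~\ref{exist}, a normalised element $z$. By Lemma~\ref{planefive} the
kernel of $\ell$ contains a plane $\Pi$ which is singular for $b$.
Lemma~\ref{main} then provides a non-central element $x$ with
$$
s_1(x)=s_2(x)=s_3(x)=s_4(x)=0\ .
$$
Since $x$ is a root of its reduced characteristic polynomial,
$x^5=\Nrd(x)$ lies in $K$. This proves (i), and (ii) follows from
Prop.~\ref{Albert}.

\Remark With $w$ as in the proof of Lemma~\ref{main}, we have shown that for
$c\in\Pi$ and $\mu\in K$
$$
\Nrd(c-\mu w)=N_{E/K}(c)+\mu^4\Nrd(w)\Trd(w^{-1}c)-\mu^5\Nrd(w)\ .
$$
The reduced norm thus defines a plane quintic curve whose equation has no terms
in $\mu$, $\mu^2$ or $\mu^3$. The coefficient of $\mu^4$ is linear in $c$, and
$x$ corresponds to the line on which it vanishes.
\medskip

We turn to the corollary. A division algebra is the tensor product of division
algebras of pairwise coprime prime power degrees. A factor of degree $2$, $3$
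or $5$ is cyclic. A factor of degree $4$ contains a Galois extension of the
centre with group $({\bf Z}/2{\bf Z})^2$, by a theorem of Albert
(\cite{A}, Chap.~XI). The tensor product of these subfields is a maximal
subfield, and its Galois group is the product of their groups. This proves (i).

For (ii), recall that the essential dimension of ${\bf PGL}_n$ is the least $d$
such that every central simple algebra of degree $n$ over an extension of $k$
is defined over a subextension of transcendence degree at most $d$. By (i) and
Kummer theory, such an algebra is Brauer equivalent to a symbol algebra
$(\alpha,\beta)_r$ with $r$ dividing $n$. It is therefore isomorphic to
$(\alpha^{n/r},\beta)_n$, which is defined over $k(\alpha,\beta)$. Hence
$d\leq2$. On the other hand, let $\bar k$ be an algebraic closure of $k$. The
symbol algebra $(s,t)_n$ over $\bar k(s,t)$ is not split. By Tsen's theorem it
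cannot be defined over a subfield of transcendence degree at most $1$ over $k$.
Hence $d=2$.

\subsection{Proof of Theorem~\ref{odd}}

\noindent Choose $E$ and $z$ as above. The kernel of $\ell$ has dimension at
least $n-1\geq2$, so (i) follows from Lemma~\ref{main}.

For (ii), let $y$ generate $E$ over $K$, so that the $y_i$ are distinct. For
$i\neq j$ let $m_{ij}=m_{ji}$ be the principal minor of $z^{-1}$ on $\{i,j\}$.
Equivalently, $m_{ij}=s_2((e_i+e_j)z^{-1})$. For $u$ and $v$ in $E$ put
$$
\omega(u,v)=\sum_{i<j}m_{ij}\,\frac{u_iv_j-u_jv_i}{y_i-y_j}\ .
$$
Each summand depends only on the unordered pair $\{e_i,e_j\}$, and
$\Gal(K_s/K)$ permutes the summands as it permutes these pairs. Thus $\omega$
is an alternating form on $E$ with values in $K$. As $n$ is odd, its radical
contains a non-zero element $v$. Extending scalars to $K_s$ and taking $u=e_i$,
we get
$$
\sum_{j\neq i}\frac{m_{ij}v_j}{y_i-y_j}=0\qquad(1\leq i\leq n)\ .
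$$
The rational function
$$
R(t)=\sum_{i<j}\frac{m_{ij}v_iv_j}{(t-y_i)(t-y_j)}
$$
vanishes at infinity and has at most simple poles. The equations just obtained
say that all its residues are zero. Hence $R=0$. Homogenising, we obtain the
identity
$$
\sum_{i<j}\frac{m_{ij}v_iv_j}{(\lambda+\mu y_i)(\lambda+\mu y_j)}=0
$$
of rational functions in $\lambda$ and $\mu$. It shows that
$s_2(vc^{-1}z^{-1})=0$ for every non-zero $c$ in $K+Ky$.

Choose such a $c$ with $\ell(cv^{-1})=0$, and put $x=zcv^{-1}$. No entry of $x$
is zero, so $x$ is non-central. We have $s_1(x)=\ell(cv^{-1})=0$. The principal
$2\times2$ minors of $z$ vanish, hence so do those of $x$, and $s_2(x)=0$.
Finally $x^{-1}=vc^{-1}z^{-1}$, so (\ref{inverse}) gives $s_{n-2}(x)=0$.

\Example When $n=3$ the kernel of $\ell$ is itself a plane, and
Lemma~\ref{main} gives a non-central $x$ with $x^3\in K$. Together with
Prop.~\ref{Albert} this is Wedderburn's theorem.

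\subsection{Proof of Theorem~\ref{prime}}

\noindent Choose $E$ and $z$ as before and write $p=2m+1$. By
Lemma~\ref{planeodd}, the kernel of $\ell$ contains a singular plane over an
extension $K'$ of degree at most $m-1=(p-3)/2$. This degree is prime to $p$.
Hence $A\otimes_KK'$ is a division algebra, and $E\otimes_KK'$ is a separable
maximal subfield of it. The element $z$ remains normalised, since its entries
are unchanged. It now suffices to apply Lemma~\ref{main} over $K'$.

\section{The unitary case}

\noindent In this section $L/K$ is a separable quadratic extension, with
non-trivial automorphism $\lambda\mapsto\bar\lambda$. We let $B$ be a division
algebra of odd degree $n\geq3$ over $L$, with a unitary involution $\tau$. We
shall run the preceding construction for $B$ over $L$, while making every
choice over $K$.

\subsection{Symmetric normalised elements}

\noindent Let $L_s$ be a separable closure of $L$ and let $\iota$ be an
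automorphism of $L_s$ extending $\lambda\mapsto\bar\lambda$. Then
$\tau\otimes\iota$ is a well-defined ring anti-automorphism of
$B\otimes_LL_s\cong M_n(L_s)$. By the Skolem--Noether theorem it is the
composite of $\iota$, the transposition and an inner automorphism. It follows
that
\begin{equation}\label{conj}
s_k(\tau(u))=\overline{s_k(u)}\qquad(u\in B,\ 1\leq k\leq n)\ .
\end{equation}

Let $\Sym(B,\tau)$ be the $K$-space of elements fixed by $\tau$. Galois descent
gives $B=\Sym(B,\tau)\otimes_KL$. Since $K$ is infinite, $\Sym(B,\tau)$ is
therefore Zariski dense in $M_n(L_s)$. So it contains an element $\theta$ whose
reduced characteristic polynomial is separable. This polynomial is the minimal
polynomial of $\theta$ over $L$, and by (\ref{conj}) its coefficients lie in
$K$. Consequently $E_0=K(\theta)$ has degree $n$ over $K$ and is fixed
pointwise by $\tau$, and
$$
E=L(\theta)=E_0\otimes_KL
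$$
is a separable maximal subfield of $B$. We use the coordinates attached to $E$
in Sect.~\ref{coord}. We also fix a non-zero $\delta$ in $L$ with
$\bar\delta=-\delta$. In characteristic $2$ one may take $\delta=1$.

\begin{lemma}\label{symmetric}
There is an element $z$ of $B$, normalised with respect to $E$, such that
$\tau(z)=z$. For such a $z$, the restrictions of $\ell$ and $\delta b$ to $E_0$
take their values in $K$.
\end{lemma}

\Proof By density we can choose $g$ in $\Sym(B,\tau)$ with no zero entry. By
Prop.~\ref{exist}, $z=\Phi(g)$ is a normalised element of $B$. The
anti-automorphism $\tau\otimes\iota$ fixes $g$ and preserves the diagonal
algebra $E\otimes_LL_s$. By Lemma~\ref{Phi}~(ii) it fixes $z$.

For $u,v,v'$ in $E_0$ it now follows from (\ref{conj}) that
$$
\overline{\Trd(uz)}=\Trd(zu)=\Trd(uz)
$$
and that
$$
\overline{\Trd(uzvzv'z)}=\Trd(zv'zvzu)=\Trd(uzv'zvz)\ .
$$
Thus $\overline{\ell(u)}=\ell(u)$ and
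$\overline{b(u,v,v')}=-b(u,v,v')$, which proves the second assertion.

\begin{prop}\label{unitaryodd}
There are a unitary involution $\tau'$ of $B$ and a non-central element $x$ of
$B$ such that
$$
\tau'(x)=x\quad\mbox{and}\quad s_1(x)=s_2(x)=s_{n-1}(x)=0\ .
$$
If $n=5$, we can arrange that also $s_3(x)=0$.
\end{prop}

\Proof Take $z$ as in Lemma~\ref{symmetric}. Choose a two-dimensional
$K$-subspace $\Pi_0$ of $E_0$ on which $\ell$ vanishes. If $n=5$, apply
Lemma~\ref{planefive} to the forms $\ell$ and $\delta b$ on $E_0$, so as to
have $b(\Pi_0,\Pi_0,E_0)=0$. By $L$-linearity we then have
$b(\Pi_0,\Pi_0,E)=0$.

Let $a,a'$ be a basis of $\Pi_0$. These elements are also independent over $L$,
so $w=a'za-aza'$ is invertible. We have $\tau(w)=-w$, hence $\delta w$ is fixed
by $\tau$. By (\ref{conj}) the $K$-linear map
$$
u\mapsto\Trd\big((\delta w)^{-1}u\big)
$$
sends $\Pi_0$ into $K$. It therefore vanishes at a non-zero vector $c$ of
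$\Pi_0$. Choose $c'$ in $\Pi_0$ with $c\wedge c'=a\wedge a'$, so that
$w=c'zc-czc'$, and put
$$
x=\delta\,c^{-1}w\ .
$$
As $s_k(x)=\delta^ks_k(c^{-1}w)$, Prop.~\ref{key} shows that $x$ is non-central
and that the stated coefficients vanish.

Finally put $\tau'(u)=c^{-1}\tau(u)c$. This is a unitary involution because
$\tau(c)=c$, and
$$
\tau'(x)=c^{-1}(\delta w)\,c^{-1}c=x\ .
$$

\subsection{Proof of Theorem~\ref{unitary}}

\noindent Let $n=5$ and take $x$ and $\tau'$ as in Prop.~\ref{unitaryodd}. Then
$\alpha=x^5=\Nrd(x)$ belongs to $L$ and is fixed by $\tau'$. So it lies in $K$,
which proves (i).

For (ii) we use the notation of the Appendix. By Prop.~\ref{Albert} we have
$[B]=(\chi,\alpha)$ in $\Br(L)$ for some $\chi$ in
$H^1(L,{\bf Z}/5{\bf Z})$. The non-trivial element of $\Gal(L/K)$ acts on both
groups, and we denote this action by a bar. The involution $\tau$ identifies
the conjugate of $B$ with its opposite algebra. Since $\bar\alpha=\alpha$, it
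follows that
$$
(\bar\chi,\alpha)=\overline{[B]}=-[B]\ .
$$
Put $\psi=3(\chi-\bar\chi)$. Then
$$
(\psi,\alpha)=6[B]=[B]\quad\mbox{and}\quad\bar\psi=-\psi\ .
$$
As $B$ is not split, $\psi$ is non-zero. It cuts out a cyclic extension $M/L$
of degree $5$ which splits $B$, and so embeds in $B$ as a maximal subfield. The
relation $\bar\psi=-\psi$ shows that $M$ is Galois over $K$ and that
$\Gal(L/K)$ acts on $\Gal(M/L)$ by inversion. Hence $\Gal(M/K)$ is dihedral of
order $10$.

\section{Appendix: Albert's criterion}

\noindent The result of this appendix is due to Albert (\cite{A}, Chap.~VII and
XI). We include a proof because in Section~4 we need to keep track of the
element $\alpha$.

Let $p$ be a prime and let $K$ be any field. To
$\chi\in H^1(K,{\bf Z}/p{\bf Z})$ and $\alpha\in K^{\times}$ one attaches a
class $(\chi,\alpha)$ in $\Br(K)$. A non-zero $\chi$ corresponds to a cyclic
extension $M/K$ of degree $p$ together with a generator $\sigma$ of its group.
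In that case $(\chi,\alpha)$ is the class of the algebra generated by $M$ and
an element $x$, subject to $x^p=\alpha$ and $xux^{-1}=\sigma(u)$ for $u\in M$.
This symbol is a cup product (see \cite{GS}, Chap.~3 and 4). It is therefore
additive in $\chi$ and functorial in $K$. For a finite separable extension
$K'/K$ it satisfies the projection formula
$$
\Cor_{K'/K}(\chi',\alpha)=(\Cor_{K'/K}\chi',\alpha)\qquad
\big(\chi'\in H^1(K',{\bf Z}/p{\bf Z}),\ \alpha\in K^{\times}\big)\ .
$$

\begin{prop}\label{Albert}
Let $A$ be a division algebra of prime degree $p$ over $K$. Suppose that $x$ is
a non-central element of $A$ with $x^p=\alpha\in K$. Then $[A]=(\chi,\alpha)$
for some $\chi$ in $H^1(K,{\bf Z}/p{\bf Z})$, and $A$ is cyclic.
\end{prop}

\Proof Suppose first that $K$ has characteristic $p$. The derivation
$\partial(u)=xu-ux$ is non-zero, and $\partial^p=0$ because $x^p$ is central.
So there is an element $u$ such that $v=\partial(u)$ is non-zero and
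$\partial(v)=0$. The element $t=xuv^{-1}$ satisfies $\partial(t)=x$, that is,
$xtx^{-1}=t+1$. Thus $K(t)$ is a subfield of degree $p$ on which conjugation by
$x$ induces an automorphism of order $p$. Hence $[A]=(\chi,\alpha)$ for the
corresponding $\chi$.

Suppose now that the characteristic is not $p$. Let $\zeta$ be a primitive
$p$-th root of unity and put $K'=K(\zeta)$. The degree $d$ of $K'/K$ divides
$p-1$, so $A'=A\otimes_KK'$ is a division algebra. By the Skolem--Noether
theorem there is a non-zero $y$ in $A'$ with $yxy^{-1}=\zeta x$. The elements
$x$ and $y$ generate $A'$, since the subalgebra they generate properly contains
the maximal subfield $K'(x)$ and $p$ is prime. As $y^p$ commutes with both, it
is central. So $K'(y)$ is cyclic of degree $p$ over $K'$, and conjugation by
$x$ generates its Galois group. Hence $[A']=(\chi',\alpha)$ for some $\chi'$.
Taking the corestriction gives
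$$
d\,[A]=(\Cor_{K'/K}\chi',\alpha)\ .
$$
Since $d$ is invertible modulo $p$, we may take
$\chi=d^{-1}\Cor_{K'/K}\chi'$.

In both cases $\chi$ is non-zero, because $A$ is not split. The cyclic algebra
defined by $\chi$ and $\alpha$ has the same degree and the same Brauer class as
$A$, so it is isomorphic to $A$.

\end{document}
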